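# The Subspace Theorem over finitely generated fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vojta proved Roth's theorem for Moriwaki heights over finitely generated extensions $K$ of $\mathbb Q$, and predicted that Schmidt's Subspace Theorem holds there too. We prove it for all fairly large polarizations, with an exceptional set that depends only on the hyperplanes. The inequality also holds with counting functions truncated at all horizontal divisors. We further prove the $abc$ conjecture over $K$ for non-constant triples, with a logarithmic error term.

## 1. Introduction

### 1.1. Setting

Let $K$ be finitely generated over $\mathbb Q$, of transcendence degree $d\ge1$. Let $k$ be the algebraic closure of $\mathbb Q$ in $K$; it is a number field.

A *polarization* of $K$ consists of a normal integral scheme $B$, flat and projective over $\mathbb Z$ with function field $K$, and nef $C^\infty$-hermitian $\mathbb Q$-line bundles $\overline H_1,\dots,\overline H_d$ on $B$. A hermitian line bundle is *big* if its generic fibre is big and some power has a nonzero section of sup norm $<1$. We write $\overline H\succsim\overline H'$ if some power of $\overline H\otimes\overline H'^{-1}$ has a nonzero section of sup norm $\le1$.

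The polarization is *big* if every $\overline H_i$ is big. Following Moriwaki [M2], it is *fairly large* if there are generically finite morphisms of arithmetic varieties $\pi:B'\to B$ and $\beta:B'\to(\mathbb P^1_{\mathbb Z})^d$, and nef and big hermitian $\mathbb Q$-line bundles $\overline{\mathcal L}_i$ on $\mathbb P^1_{\mathbb Z}$, such that
$$\pi^*\overline H_i\succsim\beta^*p_i^*\overline{\mathcal L}_i\qquad(1\le i\le d).$$
Here $p_i$ is the $i$-th projection. Big polarizations are fairly large, and fairly large ones have the Northcott property [M2, Proposition 1.1 and Theorem I].

A polarization defines a measure space $(\Omega,\mu)$ of places of $K$ ([M1, §3], [V2, §3]).

* The *archimedean* places are the points $b\in B(\mathbb C)$ that lie on no prime divisor of $B$. Here $|f|_b=|f(b)|$, and $\mu$ is given by $c_1(\overline H_1)\wedge\dots\wedge c_1(\overline H_d)$.
* The other places are the prime divisors $Y\subset B$, with counting measure. Here $|f|_Y=e^{-w(Y)\operatorname{ord}_Yf}$, where $w(Y)=\widehat{\deg}(\overline H_1\cdots\overline H_d\cdot Y)\ge0$. We call $Y$ *horizontal* if it dominates $\operatorname{Spec}\mathbb Z$, and *vertical* otherwise.

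The product formula $\int_\Omega\log|f|_v\,d\mu=0$ holds for $f\in K^*$. We assume that $B_{\mathbb Q}$ is smooth. This is no loss, since passing to a generic resolution only adds divisors with $w(Y)=0$ and preserves fair largeness.

For $x\in\mathbb P^n(K)$ and a linear form $L$ with $L(x)\ne0$, put
$$\|x\|_v=\max_i|x_i|_v,\qquad h(x)=\int_\Omega\log\|x\|_v\,d\mu,\qquad \lambda_L(x,v)=\log^+\frac{\|x\|_v}{|L(x)|_v}.$$
At a prime divisor, $\lambda_L(x,Y)=w(Y)\nu_L(x,Y)$, where
$$\nu_L(x,Y)=\big(\operatorname{ord}_YL(x)-\min_i\operatorname{ord}_Yx_i\big)^+.$$
Fix an ample line bundle $A$ on $B_{\mathbb Q}$. The *geometric degree* of $x$ is
$$\deg x=\sum_{Y\text{ horizontal}}(A^{d-1}\cdot Y_{\mathbb Q})\max_i(-\operatorname{ord}_Yx_i).$$

### 1.2. Previous results

Over number fields the Subspace Theorem is due to Schmidt and Schlickewei; see [BG, Chapter 7]. Vojta [V1] and Faltings–Wüstholz [FW] showed that the exceptional set can be chosen independently of $\varepsilon$. For geometric heights on function fields there is an effective analogue due to Wang [W]. Those heights ignore the archimedean and vertical places.

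For Moriwaki heights, the best known result is the case of $\mathbb P^1$.

**Theorem (Vojta [V2]).** *Fix a big polarization, a set $S\subset\Omega$ of finite measure, distinct $a_1,\dots,a_q\in K$, $\varepsilon>0$ and $c\in\mathbb R$. For all but finitely many $f\in K$,*
$$\int_S\sum_j\log^+\frac1{|f-a_j|_v}\,d\mu\le(2+\varepsilon)h(1:f)+c.$$

Dolce and Zucconi [DZ] extended this to a class of adelic curves. Dolce [D] and Li–Zhao [LZ] gave quantitative versions. All of these concern $\mathbb P^1$.

In the introduction of [V2], Vojta predicts that the Subspace Theorem and the $abc$ conjecture extend to this setting. To my knowledge, no proof of the former has appeared.

### 1.3. New results

Let $L_1,\dots,L_q$ be nonzero linear forms in $n+1$ variables over $K$. Throughout, $\max_J$ runs over the index sets $J$, possibly empty, for which the corresponding forms are linearly independent. Implied constants never depend on $x$.

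**Theorem A (Subspace Theorem).** *There is a finite union $Z$ of proper linear subspaces of $\mathbb P^n_K$, containing the hyperplanes $L_j=0$ and depending only on the forms, with the following property. For every fairly large polarization, every $S\subset\Omega$ of finite measure and every $\varepsilon>0$,*
$$\int_S\max_J\sum_{j\in J}\lambda_{L_j}(x,v)\,d\mu\le(n+1+\varepsilon)h(x)+O(1)\qquad\text{for }x\in\mathbb P^n(K)\setminus Z.$$

By the Northcott property, $O(1)$ can be replaced by any prescribed constant at the cost of finitely many points. So the case $n=1$ contains Vojta's theorem.

We prove a stronger inequality, which also counts high multiplicities at all horizontal divisors. For a measurable set $S\subset\Omega$ and an integer $M\ge0$, put
$$\lambda^{S,M}_L(x,v)=\begin{cases}\lambda_L(x,v)&\text{if }v\in S,\\ w(Y)\,(\nu_L(x,Y)-M)^+&\text{if }v=Y\notin S\text{ is horizontal},\\ 0&\text{otherwise.}\end{cases}$$

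**Theorem B.** *With the same $Z$, for every $\varepsilon>0$ there is an integer $M$, depending only on $K$, the forms and $\varepsilon$, with the following property. For every polarization, every $S$ of finite measure and all $x\in\mathbb P^n(K)\setminus Z$,*
$$\int_\Omega\max_J\sum_{j\in J}\lambda^{S,M}_{L_j}(x,v)\,d\mu\le(n+1+\varepsilon)h(x)+O\big(\log(2+\deg x)\big).\tag{1}$$
*If the polarization is fairly large, the error term can be replaced by $O(1)$. If the forms are defined over $k$, one can take $M=n$.*

Define the truncated horizontal counting function by
$$N^{[M]}_L(x)=\sum_{Y\text{ horizontal}}w(Y)\min\{\nu_L(x,Y),M\}.$$
The forms are in *general position* if $q\ge n+1$ and any $n+1$ of them are independent.

**Corollary C.** *In Theorem B, suppose that the polarization is fairly large, that the forms are in general position, and that $S$ contains the archimedean places. Then for $x\notin Z$,*
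$$(q-n-1-\varepsilon)h(x)\le\sum_jN^{[M]}_{L_j}(x)+\sum_j\sum_{Y\notin S\text{ vertical}}\lambda_{L_j}(x,Y)+O(1).$$

Truncating the vertical terms would give $abc$-type inequalities over the number field $k$, and we do not do this. For constant forms and points that are nondegenerate over $k$, however, the vertical terms disappear.

**Theorem D.** *Fix a fairly large polarization.*

1. *Let the $L_j$ be defined over $k$ and in general position. If the coordinates of $x\in\mathbb P^n(K)$ are linearly independent over $k$, then*
$$(q-n-1)h(x)\le\sum_jN^{[n]}_{L_j}(x)+O\big(\log(2+h(x))\big).$$
2. *For $a,b,c\in K^*$ with $a+b=c$, let $\operatorname{rad}(a,b,c)$ be the sum of $w(Y)$ over the prime divisors at which $a,b,c$ do not all have the same order. If $a/b\notin k$, then*
$$h(a:b:c)\le\operatorname{rad}(a,b,c)+O\big(\log(2+h(a:b:c))\big).$$
*Consequently the $abc$ conjecture for $K$, namely $h\le(1+\varepsilon)\operatorname{rad}+O_\varepsilon(1)$, is equivalent to the $abc$ conjecture for $k$.*

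A precursor of Theorem D, for polynomials in one variable, is Vaaler's $abc$ inequality for Mahler measure [Va].

### 1.4. Method

The starting point is the key idea of [M2]. On $(\mathbb P^1_{\mathbb Z})^d$ one can trade one factor of the polarization for a trivial bundle with a constant metric. This bounds the geometric degree by the arithmetic height (§3).

It follows that differentiating a point costs only $O(\log h)$ at the archimedean and vertical places (§4). This makes Cartan's Wronskian method [C] available.

Wronskians give no information on points of $\mathbb P^n(k)$. More generally, they lose information on points lying in proper subspaces defined over $k$, and these subspaces can have unbounded height. We use the fact that the Wronskians of maximal nonvanishing size form a vector proportional to a vector over $k$. To that vector we apply the classical Subspace Theorem (§6).

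The two estimates are joined by the tensor product theorem of [FW], from which we also take the use of slopes to define $Z$. Non-constant coefficients are handled by a version of Steinmetz's device [St] (§5).

## 2. Preliminaries

### 2.1. Weil functions

The letter $\gamma$ denotes a nonnegative integrable function on $\Omega$ that does not depend on $x$. It may change from line to line. The triangle inequality and the product formula give
$$0\le\lambda_L(x,v)-\log\frac{\|x\|_v}{|L(x)|_v}\le\gamma(v),\qquad\int_\Omega\lambda_L(x,v)\,d\mu=h(x)+O(1).\tag{2}$$

Let $\ell$ be a fixed nonzero form in the span of $\{L_j:j\in T\}$. Then $|\ell(x)|_v\le e^{\gamma(v)}\max_{j\in T}|L_j(x)|_v$. For each $v$, the quantity $\lambda_L^{S,M}(x,v)$ is a nondecreasing $1$-Lipschitz function of $\log(\|x\|_v/|L(x)|_v)$. Hence
$$\lambda^{S,M}_\ell(x,v)\ge\min_{j\in T}\lambda^{S,M}_{L_j}(x,v)-\gamma(v).\tag{3}$$

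If the forms are in general position, any $n+1$ of them span the coordinate forms. So at each place at most $n$ of the numbers $\lambda_{L_j}(x,v)$ exceed $\gamma(v)$. In that case
$$\sum_{j=1}^q\lambda^{S,M}_{L_j}(x,v)\le\max_J\sum_{j\in J}\lambda^{S,M}_{L_j}(x,v)+\gamma(v).\tag{4}$$

Define the *size* $s(x)=2+h(x)+\deg x$. For $f\in K$, let $h(f)$, $\deg f$ and $s(f)$ be the values at $(1:f)$. The usual height inequalities give
$$s(x_i/x_j)\le s(x),\qquad s(f+g),\ s(fg)\ll s(f)+s(g).$$

### 2.2. Constant points

Normalize the absolute values $|\cdot|_p$ of $k$ so that the product formula holds and a uniformizer at a finite place $p$ has absolute value $1/Np$. Let $h_k$ be the resulting height.

Horizontal places are trivial on $k$. Every other $v\in\Omega$ lies over a place $p$ of $k$, and $|a|_v=|a|_p^{\rho(v)}$ for $a\in k^*$, with $\rho(v)\ge0$. Put $\kappa_p=\int_{v\mid p}\rho\,d\mu$.

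The product formula for $K$ gives $\sum_p\kappa_p\log|a|_p=0$ for all $a\in k^*$. By Dirichlet's $S$-unit theorem, $\kappa_p=\kappa$ is independent of $p$. In particular $h=\kappa h_k$ on points defined over $k$.

**Lemma 1.** *Let $\Xi$ be a finite set of nonzero linear forms on $k^R$, and put*
$$\Phi(P,v)=\max_{J\subset\Xi}\sum_{\xi\in J}\log\frac{\|P\|_v}{|\xi(P)|_v},$$
*with $J$ running over independent subsets. Let $P_m\in k^R\setminus\{0\}$ be a sequence such that each nonzero linear form over $k$ vanishes at $P_m$ for only finitely many $m$. If $S$ has finite measure and $\eta>0$, then for large $m$,*
$$\int_S\Phi(P_m,v)\,d\mu\le(R+\eta)h(P_m)+O(1).$$

*Proof.* The function $\Phi$ is nonnegative and vanishes at horizontal places. Let $T$ be the finite set of places of $k$ lying below $S$. The integral is at most $\kappa\sum_{p\in T}\Phi(P_m,p)$.

The Subspace Theorem over $k$ [BG, §7.2] states that
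$$\sum_{p\in T}\Phi(P,p)\le(R+\eta)h_k(P)+O(1)$$
for all $P$ outside a finite union of proper subspaces of $k^R$. (For $R=1$ this is trivial.) For large $m$, the point $P_m$ avoids that union. ∎

### 2.3. Multifiltered spaces

Let $V\ne0$ be a finite-dimensional $k$-vector space with finitely many decreasing filtrations $(V_\sigma^{\ge t})_{t\in\mathbb R}$. Assume that $V_\sigma^{\ge0}=V$ and that $V_\sigma^{\ge t}=0$ for large $t$. Put
$$\operatorname{wt}(V)=\sum_\sigma\int_0^\infty\dim V_\sigma^{\ge t}\,dt.$$
Quotients carry the image filtrations, and tensor products carry the tensor product filtrations. The *minimal slope* $\operatorname{sl}(V)$ is the minimum of $\operatorname{wt}(Q)/\dim Q$ over the nonzero quotients $Q$ of $V$.

The theorem of Faltings and Wüstholz [FW, §4], that tensor products of semistable multifiltered spaces are semistable, gives
$$\operatorname{sl}(V^{\otimes r})=r\operatorname{sl}(V).\tag{5}$$
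The dual statement, for maximal slopes, is [A, Theorem 0.7].

## 3. The height bounds the degree

The following argument is Moriwaki's; compare Proposition 2.1 and the Appendix of [M2].

**Lemma 2.** *For a fairly large polarization, $\deg x\ll1+h(x)$ on $\mathbb P^n(K)$.*

*Proof.* Take $\pi,\beta,\overline{\mathcal L}_i$ as in the definition, and put $\overline{\mathcal N}_i=\beta^*p_i^*\overline{\mathcal L}_i$. Let $\overline{\mathcal O}_c$ be the trivial bundle with $\|1\|=e^{-c}$. Since the $\overline{\mathcal L}_i$ are big, there is $c>0$ with $\overline{\mathcal N}_i\succsim\overline{\mathcal O}_c$ for all $i$.

Pass to a birational model of $B'$ on which $x$ defines a morphism to $\mathbb P^n_{\mathbb Z}$. Let $\overline{\mathcal X}$ be the pull-back of $\mathcal O(1)$ with the Fubini–Study metric. It is nef, and by [M1, §3.3],
$$\overline{\mathcal X}\cdot\pi^*\overline H_1\cdots\pi^*\overline H_d=(\deg\pi)\,h(x)+O(1).$$
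An arithmetic intersection number is monotone for $\succsim$ in one factor when the other factors are nef [M1, §2]. So for each $i$,
$$(\deg\pi)\,h(x)+O(1)\ \ge\ \overline{\mathcal X}\cdot\prod_j\overline{\mathcal N}_j\ \ge\ \overline{\mathcal X}\cdot\overline{\mathcal O}_c\cdot\prod_{j\ne i}\overline{\mathcal N}_j\ =\ c\,\Big(\mathcal X\cdot\prod_{j\ne i}\mathcal N_j\Big)_{\mathbb Q}.$$

Now work on the generic fibre, and put $\mathcal N=\sum_j\mathcal N_j$. Since $\mathcal N_j^2=0$, we have
$$\mathcal N^{d-1}=(d-1)!\sum_i\prod_{j\ne i}\mathcal N_j.$$
Hence $\mathcal X\cdot\mathcal N^{d-1}\ll1+h(x)$.

The class $\mathcal N$ is nef and big on $B'_{\mathbb Q}$. So $a\mathcal N-\pi^*A$ is $\mathbb Q$-effective for some $a$ independent of $x$. Therefore
$$(\deg\pi)\deg x=\mathcal X\cdot(\pi^*A)^{d-1}\le a^{d-1}\,\mathcal X\cdot\mathcal N^{d-1}\ll1+h(x).\qquad∎$$

## 4. Derivatives and Wronskians

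In this section the polarization is arbitrary. Fix a transcendence basis $z_1,\dots,z_d$ of $K$. The derivations $D_i=\partial/\partial z_i$ of $K$ commute, and their common kernel is $k$. For $\alpha\in\mathbb N^d$, write $D^\alpha=\prod_i D_i^{\alpha_i}$.

**Lemma 3.** *There are integers $e_Y\ge0$, almost all zero, such that for all $i$ and all $f\in K^*$:*

* (a) *$\operatorname{ord}_YD_if\ge-e_Y$ if $\operatorname{ord}_Yf\ge0$;*
* (b) *$\operatorname{ord}_YD_if\ge\operatorname{ord}_Yf-1-e_Y$;*
* (c) *$\operatorname{ord}_YD_if\ge\operatorname{ord}_Yf-e_Y$ if $Y$ is vertical.*

*Proof.* Cover $B$ by finitely many spectra of finitely generated rings. The derivatives of the generators have finitely many poles, so (a) follows from the product and quotient rules.

For (b), write $f=\varpi^mu$, with $\varpi$ a uniformizer and $u$ a unit at $Y$. Then $D_if/f=mD_i\varpi/\varpi+D_iu/u$, and (a) applies.

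For (c), let $Y$ lie over the prime number $p$, and put $m=\operatorname{ord}_Yp$. Then $u=f^m/p^{\operatorname{ord}_Yf}$ is a unit at $Y$, and $D_iu/u=mD_if/f$. So (c) holds after increasing $e_Y$ by $\operatorname{ord}_Y(m)$. Almost all fibres of $B$ are smooth, so $m=1$ for almost all vertical $Y$. ∎

The next lemma is an arithmetic version of Nevanlinna's lemma on the logarithmic derivative. Its proof uses the classical singular area form; compare [Vi].

**Lemma 4.** *For each $\alpha$ and all $f\in K^*$,*
$$\int_{B(\mathbb C)}\log^+|D^\alpha f/f|\,d\mu\ll_\alpha\log s(f).$$

*Proof.* First let $D=D_i$. We may assume that $f\notin k$, so that $f$ is nonconstant on each component of $X=B(\mathbb C)$. Let $\omega$ be a Kähler form in $c_1(A)$. Since $X$ is compact, $\mu\le C\omega^d$ on $X$ for some constant $C$.

Put
$$\Psi=\frac{\sqrt{-1}\,dz\wedge d\bar z}{|z|^2(1+\log^2|z|)},\qquad u=\frac{\|df\|_\omega^2}{|f|^2(1+\log^2|f|)}.$$
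The form $\Psi$ has finite mass on $\mathbb C^*$, and $u\,\omega^d$ is a constant multiple of $f^*\Psi\wedge\omega^{d-1}$.

The zero divisor of $f-z$ is linearly equivalent to the polar divisor of $f$. So $\int_{f=z}\omega^{d-1}\le\deg f$. Integrating along the fibres of $f$ gives $\int_Xu\,d\mu\ll\deg f$. The product formula gives $\int_X\big|\log|f|\big|\,d\mu\le2h(f)$.

Pointwise, we have
$$\log^+|Df/f|\le\log^+\|D\|_\omega+\tfrac12\log(1+u)+\log\big(1+\big|\log|f|\big|\big).$$
The first term is integrable, because $D$ is a meromorphic vector field. By concavity of the logarithm, the other two terms have integral $O(\log s(f))$. This proves the case $|\alpha|=1$.

By Lemma 3(a) and (b), the pole order of $Df$ at $Y$ is at most twice that of $f$, plus $e_Y$. Together with the case just proved, this gives $s(Df)\ll s(f)$. If $D^\alpha f\ne0$, then $D^\alpha f/f$ is therefore a product of $|\alpha|$ factors $D_ig/g$ with $s(g)\ll s(f)$. The general case follows. ∎

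Call a finite set $\Lambda\subset\mathbb N^d$ a *staircase* if $\alpha\in\Lambda$ and $\alpha'\le\alpha$ coordinatewise imply $\alpha'\in\Lambda$. If $|\Lambda|=r$, then $|\alpha|\le r-1$ for all $\alpha\in\Lambda$. In particular there are finitely many staircases of size $r$. Put
$$\operatorname{Wr}_\Lambda(f_1,\dots,f_r)=\det(D^\alpha f_i)_{\alpha\in\Lambda,\ 1\le i\le r}.$$
This is $k$-multilinear and alternating. By Leibniz's rule and row operations,
$$\operatorname{Wr}_\Lambda(gf_1,\dots,gf_r)=g^r\operatorname{Wr}_\Lambda(f_1,\dots,f_r).\tag{6}$$

We recall the proof of the standard nonvanishing criterion.

**Lemma 5.** *If $f_1,\dots,f_r$ are linearly independent over $k$, then $\operatorname{Wr}_\Lambda(f_1,\dots,f_r)\ne0$ for some staircase $\Lambda$.*

*Proof.* Put $\mathbf f=(f_1,\dots,f_r)$, and let $V\subset K^r$ be the $K$-span of all $D^\alpha\mathbf f$. It is stable under each $D_i$.

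Take the reduced echelon basis of $V$. Each derivative of a basis vector lies in $V$ and has zero pivot entries, so it vanishes. Thus $V$ is defined over $k$. Since $\mathbf f\in V$ satisfies no linear relation over $k$, we get $V=K^r$.

Order $\mathbb N^d$ by degree and then lexicographically. Let $\Lambda$ be the set of $\alpha$ for which $D^\alpha\mathbf f$ is not in the $K$-span of its predecessors. These vectors form a basis of $K^r$. Differentiating a relation shows that the complement of $\Lambda$ is stable under increasing a coordinate. So $\Lambda$ is a staircase. ∎

**Proposition 6.** *Fix linear forms $\ell_1,\dots,\ell_r$ over $K$, a staircase $\Lambda$ of size $r$, and an integer $M\ge r-1$. Let $S$ be a measurable set containing only finitely many horizontal divisors. Let $x\in K^{n+1}$ satisfy $\ell_i(x)\neq0$ for all $i$. Then there is a function $\theta_x\ge0$ with $\int_\Omega\theta_x\,d\mu\ll\log s(x)$ such that, for all $v\in\Omega$,*
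$$\log\big|\operatorname{Wr}_\Lambda(\ell_1(x),\dots,\ell_r(x))\big|_v+\sum_{i=1}^r\lambda^{S,M}_{\ell_i}(x,v)\le r\log\|x\|_v+\theta_x(v).$$

*Proof.* By (6), the inequality is unchanged when $x$ is rescaled. So we may rescale separately at each place. Write $f_i=\ell_i(x)$.

*Archimedean and vertical places.* Scale $x$ so that one coordinate is $1$. Then $s(f_i)\ll s(x)$. We have
$$\operatorname{Wr}_\Lambda(f_1,\dots,f_r)=f_1\cdots f_r\det(D^\alpha f_i/f_i).$$
The integral of $\log^+|\det(D^\alpha f_i/f_i)|_v$ over the archimedean places is $O(\log s(x))$, by Lemma 4. Its sum over the vertical places is $O(1)$, by Lemma 3(c). Now apply (2) and the inequality $\lambda^{S,M}_{\ell_i}\le\lambda_{\ell_i}$.

*Horizontal places.* Scale $x$ so that $\min_j\operatorname{ord}_Yx_j=0$, and put $\nu_i=\nu_{\ell_i}(x,Y)$. Outside a fixed finite set of $Y$, we have $e_Y=0$, $Y\notin S$, and the coefficients of the $\ell_i$ are regular at $Y$. For these $Y$, Lemma 3(a) and (b) give
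$$\operatorname{ord}_YD^\alpha f_i\ge(\nu_i-|\alpha|)^+\ge(\nu_i-M)^+\qquad(\alpha\in\Lambda).$$
So the inequality holds with $\theta_x(Y)=0$. At each remaining $Y$, Lemma 3(b) gives $\operatorname{ord}_YD^\alpha f_i\ge\nu_i-O(1)$. So it holds there with $\theta_x(Y)=O(1)$. ∎

## 5. The exceptional set

This section is linear algebra and does not involve the polarization.

Let $K_0\subset K$ be the field generated over $k$ by the coefficients of the $L_j$. Let $E$ be the space of linear forms in $n+1$ variables over $K_0$. Put $I=\mathfrak S_q\times\{1,\dots,q\}$, and for $\iota=(\sigma,i)\in I$ put
$$F_\iota=F_{\sigma,i}=\operatorname{span}_{K_0}(L_{\sigma(1)},\dots,L_{\sigma(i)}).$$

Let $\tau\in\mathbb R_{\ge0}^I$. For $K_0$-subspaces $W\subset E$ and finite-dimensional $k$-subspaces $G\subset E$, define
$$\phi_\tau(W)=\sum_\iota\tau_\iota\dim_{K_0}(W\cap F_\iota)-\dim_{K_0}W,$$
$$\psi_\tau(G)=\sum_\iota\tau_\iota\dim_k(G\cap F_\iota)-\dim_kG.$$
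Since $(W+W')\cap F_\iota\supset(W\cap F_\iota)+(W'\cap F_\iota)$, we have
$$\phi_\tau(W+W')+\phi_\tau(W\cap W')\ge\phi_\tau(W)+\phi_\tau(W').\tag{7}$$
The same inequality holds for $\psi_\tau$.

The function $\phi_\tau$ takes finitely many values. By (7), the intersection of two maximizers is a maximizer. So there is a smallest maximizer, which we call $W_\tau$.

**Lemma 7.** *Only finitely many subspaces occur as $W_\tau$. They are defined over the field $K_1$ generated over $\mathbb Q$ by the coefficients of the $L_j$, and they depend only on the forms.*

*Proof.* Suppose that $W_\tau$ and $W_{\tau'}$ have the same dimension and meet each $F_\iota$ in the same dimension. Then $W_{\tau'}$ maximizes $\phi_\tau$. So it contains $W_\tau$, and the two are equal. There are only finitely many possible lists of dimensions, which proves finiteness.

Now make the same construction over $\overline{K_1}=\overline{K_0}$. By uniqueness, the smallest maximizer is invariant under $\operatorname{Gal}(\overline{K_1}/K_1)$, so it descends to $K_1$. It therefore gives the smallest maximizer over every intermediate field. ∎

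**Definition.** Let $Z$ be the union of the hyperplanes $L_j=0$ and of the subspaces
$$\{x:\ell(x)=0\text{ for all }\ell\in W_\tau\},\qquad W_\tau\neq0.$$

Wronskians are only $k$-linear, so we must replace $W_\tau$ by a finite-dimensional $k$-space. Call $G$ *$\tau$-positive* if $\psi_\tau(G)>\psi_\tau(G')$ for every proper $k$-subspace $G'\subsetneq G$.

**Proposition 8.** *For every $\tau$ there is a $\tau$-positive space $G$ whose $K_0$-span is $W_\tau$.*

*Proof.* Drop $\tau$ from the notation, and put $W=W_\tau$. If $G$ is positive and $G'$ is arbitrary, then (7) for $\psi$ gives
$$\psi(G'+G)\ge\psi(G'),\quad\text{with equality only if }G\subset G'.\tag{8}$$
Applying (8) twice shows that a sum of two positive spaces is positive. If $G$ is positive and $b\in K_0^*$, then $bG$ is positive, because each $F_\iota$ is a $K_0$-subspace.

Choose a positive $G_0\subset W$, possibly zero, whose $K_0$-span $W'$ has maximal dimension. Then every positive subspace of $W$ lies in $W'$. We shall show that $\phi(W)\le\phi(W')$. Since $W$ is the smallest maximizer, this forces $W'=W$.

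Let $\mathcal U$ be the family of all spaces $W\cap F_\iota$ and $W'\cap F_\iota$. Choose a finite set $\Sigma\subset W$ that contains a $k$-basis of $G_0$ and, for each $U\in\mathcal U$, a $K_0$-basis of $W$ extending a basis of $U$.

Fix a $K_0$-basis $(e_i)$ of $W$. Let $\Gamma_1\subset K_0$ be the $k$-span of $1$ and of the coordinates of the elements of $\Sigma$. Let $\Gamma_l$ be the $k$-span of the $l$-fold products of elements of $\Gamma_1$. The sequence $\dim_k\Gamma_l$ is nondecreasing and polynomially bounded. Hence
$$\liminf_{l\to\infty}\frac{\dim_k\Gamma_{l+1}}{\dim_k\Gamma_l}=1.$$

Given $\eta>0$, we can therefore choose $l$ so that $u=\dim_k\Gamma_l$ and $V=\bigoplus_i\Gamma_{l+1}e_i$ satisfy
$$\Gamma_l\Sigma\subset V,\qquad\dim_kV\le u(\dim_{K_0}W+\eta).$$
For $U\in\mathcal U$, the space $V$ contains the $\Gamma_l$-span of a basis of $U$, and also the $\Gamma_l$-span of a basis of a complement of $U$ in $W$. So
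$$u\dim_{K_0}U\le\dim_k(V\cap U)\le u(\dim_{K_0}U+\eta).\tag{9}$$

Let $G_1$ be the smallest maximizer of $\psi$ among the $k$-subspaces of $V$. It is positive, so $G_1\subset V\cap W'$. The space $\Gamma_lG_0\subset V$ is a finite sum of positive spaces, so it is positive. By (8) it lies in $G_1$. Thus $\dim_kG_1\ge u\dim_{K_0}W'$.

Combining these facts with (9) gives
$$u\big(\phi(W)-\eta\big)\le\psi(V)\le\psi(G_1)\le u\Big(\phi(W')+\eta\sum_\iota\tau_\iota\Big).$$
Divide by $u$ and let $\eta\to0$. ∎

## 6. Proof of Theorems A and B

### Step 1. The choice of $M$

Consider the compact set
$$\mathcal T=\Big\{\tau\in\mathbb R_{\ge0}^I:\ \sum_\iota\tau_\iota\le q,\quad\sum_\iota\tau_\iota\dim_{K_0}F_\iota\ge n+1+\varepsilon\Big\}.$$
For $\tau\in\mathcal T$ we have $\phi_\tau(E)\ge\varepsilon$, so $W_\tau\ne0$.

For a fixed $G$, being $\tau$-positive amounts to finitely many strict linear inequalities on $\tau$. It is therefore an open condition. By Proposition 8 and compactness, there is a finite collection $\mathcal G$ of finite-dimensional $k$-subspaces of $E$ with two properties:

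* each $G\in\mathcal G$ spans some nonzero $W_{\tau'}$ over $K_0$;
* for each $\tau\in\mathcal T$, some $G\in\mathcal G$ is $\tau$-positive.

Choose $M\ge0$ with $\dim_kG\le M+1$ for all $G\in\mathcal G$. This choice does not involve $S$ or the polarization. If $K_0=k$, then $\dim_kE=n+1$, so $M=n$ is allowed.

### Step 2. A sequence of counterexamples

For $x\notin Z$, write $a_j(v)=\lambda^{S,M}_{L_j}(x,v)$. Partition $\Omega$ into measurable sets $\Omega_\sigma(x)$, for $\sigma\in\mathfrak S_q$, so that $a_{\sigma(1)}\ge\dots\ge a_{\sigma(q)}$ on $\Omega_\sigma(x)$.

On $\Omega_\sigma(x)$, put $\delta_i=a_{\sigma(i)}-a_{\sigma(i+1)}$ for $i<q$, and $\delta_q=a_{\sigma(q)}$. Define
$$t_{\sigma,i}(x)=\int_{\Omega_\sigma(x)}\delta_i\,d\mu\ \ge0.$$
If $J$ is independent, then on $\Omega_\sigma(x)$,
$$\sum_{j\in J}a_j=\sum_i\delta_i\,\big|J\cap\{\sigma(1),\dots,\sigma(i)\}\big|\le\sum_i\delta_i\dim_{K_0}F_{\sigma,i}.$$
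So the left side of (1) is at most $\sum_\iota t_\iota(x)\dim_{K_0}F_\iota$. By (2), both the left side of (1) and $\sum_\iota t_\iota(x)=\int_\Omega\max_ja_j\,d\mu$ are at most $q\,h(x)+O(1)$.

Suppose that (1) fails. Then there are points $x_m\notin Z$, of heights $h_m$, at which the left side exceeds
$$(n+1+\varepsilon)h_m+m\log(2+\deg x_m).$$
Comparing with the upper bound $qh_m+O(1)$ gives
$$h_m\to\infty,\qquad\log s(x_m)=o(h_m).\tag{10}$$
After passing to a subsequence, $t(x_m)/h_m$ converges to some $\tau\in\mathcal T$. Fix a $\tau$-positive $G\in\mathcal G$, and fix homogeneous coordinates for each $x_m$.

### Step 3. Vectors over $k$

Since $x_m\notin Z$, the $k$-linear evaluation map $G\to K$, $\ell\mapsto\ell(x_m)$, is nonzero. Pass to a subsequence on which its rank $r$ is constant. Then $1\le r\le M+1$.

By Lemma 5, after passing to a further subsequence, there is a single staircase $\Lambda$ for which all the $k$-linear maps
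$$\textstyle\bigwedge^r_kG\to K,\qquad\ell_1\wedge\dots\wedge\ell_r\mapsto\operatorname{Wr}_\Lambda(\ell_1(x_m),\dots,\ell_r(x_m))$$
are nonzero. Each of them factors through the top exterior power of the image of $G$ in $K$, which is one-dimensional over $k$. So the $m$-th map equals $g_mP_m$, where $g_m\in K^*$ and $P_m:\bigwedge^rG\to k$ is a nonzero linear form.

Choose a subspace of $\bigwedge^rG$ of maximal dimension among those annihilated by $P_m$ for infinitely many $m$, and keep only those $m$. Let $Q$ be the quotient by this subspace, and put $R=\dim_kQ\ge1$.

We regard $P_m$ as an element of $Q^\vee$. By maximality, each nonzero $\xi\in Q$ satisfies $P_m(\xi)\ne0$ for all large $m$. So Lemma 1 applies to the sequence $(P_m)$.

### Step 4. Bases of large weight

For each $\sigma$, choose a $k$-basis of $G$ adapted to the flag $G\cap F_{\sigma,1}\subset\dots\subset G\cap F_{\sigma,q}$. Give a basis element $\ell$ the weight
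$$\operatorname{wt}_\sigma(\ell)=\sum_{i:\ \ell\in F_{\sigma,i}}\tau_{\sigma,i}.$$
Let $G_\sigma^{\ge t}$ be the span of the basis elements of weight at least $t$. It equals $G\cap F_{\sigma,i}$ when $\sum_{j>i}\tau_{\sigma,j}<t\le\sum_{j\ge i}\tau_{\sigma,j}$.

Hence, for every proper subspace $G'\subsetneq G$,
$$\operatorname{wt}(G/G')-\dim_k(G/G')=\psi_\tau(G)-\psi_\tau(G')>0.$$
Thus $\operatorname{sl}(G)>1$. Since $Q$ is a quotient of $G^{\otimes r}$, (5) gives
$$\Delta:=\operatorname{wt}(Q)>rR.\tag{11}$$

For each $\sigma$, list the $r$-fold tensors of elements of the $\sigma$-basis by decreasing total weight. Keep a tensor whenever its image in $Q$ is independent of the images already kept. This gives a basis $\xi_{\sigma,1},\dots,\xi_{\sigma,R}$ of $Q$ adapted to the $\sigma$-filtration. Write $\xi_{\sigma,b}$ as the image of the kept tensor $\ell_{\sigma,b,1}\otimes\dots\otimes\ell_{\sigma,b,r}$. Then
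$$\sum_{\sigma,b,e}\operatorname{wt}_\sigma(\ell_{\sigma,b,e})=\Delta.\tag{12}$$

Let $\Xi$ be the set of all $\xi_{\sigma,b}$. Use the $\xi_{\mathrm{id},b}$ as coordinates on $Q^\vee$, so that $\|P_m\|_v=\max_b|P_m(\xi_{\mathrm{id},b})|_v$. Take $m$ so large that $P_m(\xi)\ne0$ for all $\xi\in\Xi$. The corresponding Wronskians are then nonzero, and so are all the values $\ell_{\sigma,b,e}(x_m)$.

### Step 5. The contradiction

Apply Proposition 6 to the finitely many tuples $(\ell_{\sigma,b,e})_e$. By (10), there are functions $\theta_m\ge0$ with $\int\theta_m\,d\mu=o(h_m)$ such that, for all $\sigma$, $b$ and $v$,
$$\log|g_m|_v+\log|P_m(\xi_{\sigma,b})|_v+\sum_e\lambda^{S,M}_{\ell_{\sigma,b,e}}(x_m,v)\le r\log\|x_m\|_v+\theta_m(v).\tag{13}$$
In particular,
$$\log|g_m|_v+\log\|P_m\|_v\le r\log\|x_m\|_v+\theta_m(v).\tag{14}$$
Integrating (14) and using the product formula gives $h(P_m)\le(r+o(1))h_m$.

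For $v\in\Omega_\sigma(x_m)$, put
$$U_m(v)=\sum_{b,e}\lambda^{S,M}_{\ell_{\sigma,b,e}}(x_m,v).$$
Let $\ell$ be one of the forms in this sum. If $i_0$ is the least index with $\ell\in F_{\sigma,i_0}$, then (3) gives
$$\lambda^{S,M}_\ell(x_m,v)+\gamma(v)\ \ge\ a_{\sigma(i_0)}(v)\ =\sum_{i:\ \ell\in F_{\sigma,i}}\delta_i(v).$$
If there is no such index, the sum on the right is empty and the bound is trivial. Integrate, and use (12) together with $t(x_m)/h_m\to\tau$. This gives
$$\int_\Omega U_m\,d\mu\ge(\Delta-o(1))h_m.\tag{15}$$

We claim that for every $v\in\Omega$,
$$R\log|g_m|_v+R\log\|P_m\|_v+U_m(v)\le rR\log\|x_m\|_v+R\theta_m(v)+\mathbf 1_S(v)\,\Phi(P_m,v).\tag{16}$$
Let $v\in\Omega_\sigma(x_m)$. There are three cases.

* If $v\in S$, sum (13) over $b$. The $\xi_{\sigma,b}$ are independent, so they form one of the sets $J$ in the definition of $\Phi$.
* If $v\notin S$ is horizontal, again sum (13) over $b$. The place is trivial on $k$, so $|P_m(\xi_{\sigma,b})|_v=\|P_m\|_v=1$.
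* Otherwise $U_m(v)=0$, and (16) is $R$ times (14).

Integrate (16), using the product formula for $g_m$, the bound (15) and Lemma 1. For every $\eta>0$ we obtain
$$R\,h(P_m)+\Delta h_m\le rR\,h_m+(R+\eta)h(P_m)+o(h_m).$$
Since $h(P_m)\le(r+o(1))h_m$, it follows that $\Delta\le rR+\eta r$. For small $\eta$ this contradicts (11). This proves (1).

Finally, suppose that the polarization is fairly large. By Lemma 2, $\log(2+\deg x)\ll\log(2+h(x))$. Apply (1) with $\varepsilon/2$ and the corresponding $M$. The error term is then at most $\frac\varepsilon2h(x)+O(1)$. This completes the proof of Theorem B. Restricting the integral to $S$ gives Theorem A. ∎

## 7. Proof of Corollary C and Theorem D

**Proof of Corollary C.** Since $S$ contains the archimedean places, (2) gives
$$\int_\Omega\lambda^{S,M}_{L_j}(x,v)\,d\mu\ge h(x)-N^{[M]}_{L_j}(x)-\sum_{Y\notin S\text{ vertical}}\lambda_{L_j}(x,Y)-O(1).$$
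Sum over $j$, and apply (4) and Theorem B. ∎

**Proof of Theorem D.** (1) Let $S$ consist of all archimedean and all vertical places, and take $M=n$. By Lemma 5, $g=\operatorname{Wr}_\Lambda(x_0,\dots,x_n)$ is nonzero for one of finitely many staircases $\Lambda$.

Let $|J|=n+1$. Since the forms are defined over $k$, the Wronskian of $(L_j(x))_{j\in J}$ is $g$ times a nonzero constant depending only on $J$. Proposition 6 and (4) therefore give
$$\sum_{j=1}^q\lambda^{S,n}_{L_j}(x,v)\le(n+1)\log\|x\|_v-\log|g|_v+\theta_x(v),$$
where $\int\theta_x\,d\mu\ll\log s(x)$.

By (2), the $j$-th term on the left has integral $h(x)-N^{[n]}_{L_j}(x)+O(1)$. By Lemma 2, $\log s(x)\ll\log(2+h(x))$. Integrating proves part (1).

(2) Apply part (1) to $x=(a:b)$ and the forms $X_0$, $X_1$, $X_0+X_1$. At a given $Y$, at most one of the three multiplicities is positive. One is positive exactly when the orders of $a,b,c$ are not all equal. Also $h(a:b:c)=h(a:b)+O(1)$. This gives the stated inequality.

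The remaining triples are proportional to triples in $k$. For these, §2.2 gives $h=\kappa h_k$, and $\kappa>0$ by the Northcott property. Almost all fibres of $B$ are reduced, so $\sum_{Y\mid p}w(Y)=\kappa\log Np$ for almost all finite places $p$ of $k$. Hence $\operatorname{rad}=\kappa\operatorname{rad}_k+O(1)$, where $\operatorname{rad}_k$ is the usual logarithmic radical. So for these triples the $abc$ conjecture for $K$ is exactly the $abc$ conjecture for $k$. ∎
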